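# Generic collapse of the Chern–Ricci flow to a point on Hopf and other complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Chern–Ricci flow on a Hopf surface has been conjectured to converge to a circle. We prove a diameter bound and Gromov–Hausdorff precompactness for every initial metric on every Hopf surface. We then show that for a generic Gauduchon initial metric the limit is a point. The same generic behaviour holds on every minimal surface on which the flow has a finite-time singularity, including class VII surfaces with $b_2>0$. The circle conjecture fails even in the $\partial\bar\partial$-class of the standard Hopf metric: we find an open set of potentials for which the flow shrinks to a point through a Type II singularity.

## 1. Introduction

Let $\omega(t)$, $0\le t<T$, be the maximal solution of the Chern–Ricci flow
$$\partial_t\omega=-\mathrm{Ric}(\omega),\qquad \omega(0)=\omega_0,$$
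on a compact connected complex surface $M$. A metric is *Gauduchon* if $\partial\bar\partial\omega_0=0$.

### Previous results

On Hopf surfaces, and on minimal class VII surfaces with $b_2>0$, the volume of a Gauduchon solution tends to zero in finite time [TW15]. Tosatti and Weinkove showed that the explicit solution starting at the standard Hopf metric $\omega_H$ converges to a circle [TW13]. They conjectured the same behaviour for every initial metric [TW22, §4.4].

The main evidence is the estimate $\omega(t)\le C\omega_0$. It was proved in the $\partial\bar\partial$-class of $\omega_H$ in [TW15, §8]. Edwards [E] extended it to the class of the Gauduchon–Ornea metric on primary Hopf surfaces of class 1.

To my knowledge, no diameter bound was known for general initial data on any Hopf surface, or on any class VII surface with $b_2>0$. On Kato surfaces, Angella and Corrêa [AC] treat special solutions on the noncompact complement of the rational curves. Sun [S] proves diameter bounds and convergence on minimal surfaces of general type, where the normalized flow is immortal and does not collapse.

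### New results

Let $\mathcal U$ be the set of non-Kähler Gauduchon metrics on $M$ for which $T<\infty$ and no $(-1)$-curve has area tending to zero as $t\to T$. It contains every non-Kähler Gauduchon metric when $M$ is one of the following:

> (†) a Hopf surface, a minimal class VII surface with $b_2>0$, $\mathbb P^2$, or a minimal ruled surface.

**Theorem A.** *Suppose that $\omega_0\in\mathcal U$, or that $\omega_0$ is any Hermitian metric on any Hopf surface. There is $c>0$ such that the metric balls of $\omega(t)$ satisfy*
$$\int_{B_t(x,r)}\omega_0^2\ge c\,r^{25}\qquad(x\in M,\ 0<r\le1,\ 0\le t<T).$$
*Hence the spaces $(M,\omega(t))$ have bounded diameter and are precompact in the Gromov–Hausdorff topology.*

**Theorem B.** *Let $M$ be any compact complex surface. For a residual, hence dense, set of Gauduchon metrics $\omega_0$ in the $C^\infty$ topology, one of the following holds:*

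1. *$T=\infty$;*
2. *the area of some $(-1)$-curve tends to zero as $t\to T$;*
3. *$\operatorname{diam}(M,\omega(t))\to0$ as $t\to T$.*

*In particular, on every surface in (†) the generic Gauduchon solution converges to a point.*

One might hope to save the circle conjecture by restricting to the $\partial\bar\partial$-classes considered in [TW15, E]. This also fails. Let
$$H_\ell=(\mathbb C^2\setminus\{0\})/(z\sim e^{\ell/2}z),\qquad \omega_H=|z|^{-2}\,i\partial\bar\partial|z|^2 .$$

**Theorem C.** *For every sufficiently large $\ell$ there is a nonempty $C^2$-open set of smooth functions $\varphi_0$ on $H_\ell$ such that the flow from $\omega_H+i\partial\bar\partial\varphi_0>0$ has the following properties.*

1. *There is a point $p$ such that, for every $N$, $\omega(t)^2=O((T-t)^N)$ locally uniformly on $H_\ell\setminus\{p\}$.*
2. *The Chern scalar curvature satisfies $\limsup_{t\to T}(T-t)R(x,t)=\infty$ for every $x\ne p$.*
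3. *$\operatorname{diam}(H_\ell,\omega(t))\to0$.*

By contrast, finite-time singularities of the Kähler–Ricci flow on compact surfaces are always of Type I [CCHZ, XZ].

The circle does appear under a symmetry assumption. Section 7 shows that for invariant data in Edwards' classes, including the Gauduchon–Ornea metrics themselves, every subsequential limit is a circle. We do not prove that its length is unique, and we do not classify all non-generic limits.

The proof of Theorem A uses exponentially weighted integration by parts, in the spirit of the zero-order estimates of Cherrier and Tosatti–Weinkove [TW10]. Theorem B rests on the fact that $d\omega(t)=d\omega_0$ does not change along the flow. This forces limits of distance functions to be first integrals of a fixed vector field. Theorem C is proved by an induction on scales.

## 2. Preliminaries

For a real 1-form $a$ put $a^c=\frac i2(a^{0,1}-a^{1,0})$, so that $dd^c=i\partial\bar\partial$. We normalize Riemannian metrics by $2a\wedge b^c\wedge\omega=\langle a,b\rangle_\omega\,\omega^2$. Then $|df|_\omega\le1$ means $df\wedge d^cf\le\omega$. With $\tau=\operatorname{tr}_{\omega_0}\omega$ and $|\cdot|_0=|\cdot|_{\omega_0}$,
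$$|a|_0^2\le\tau|a|_\omega^2,\qquad |a|_\omega^2\,\omega^2\le\tau|a|_0^2\,\omega_0^2.\tag{2.1}$$
Along the flow, $\partial_t\log\omega^2=-R$ and $\partial_tR=\Delta R+|\mathrm{Ric}|^2$. So if $T<\infty$, the maximum principle gives
$$R\ge-C,\qquad \omega(t)^2\le C\omega_0^2.\tag{2.2}$$

Fix a Gauduchon metric $\omega_*$ and put $\varrho=\mathrm{Ric}(\omega_*)$. For real $dd^c$-closed $(1,1)$-forms let $Q(\alpha,\alpha')=\int\alpha\wedge\alpha'$. Adding a $dd^c$-exact form to either argument does not change $Q$. We use two known results.

* **[TW15, Theorem 1.3, Corollary 1.4].** For Gauduchon $\omega_0$, the time $T$ is the first time at which either $\int_M(\omega_0-t\varrho)^2$ vanishes, or $\int_D(\omega_0-t\varrho)$ vanishes for some irreducible curve $D$ with $D^2<0$.
* **Buchdahl's criterion [B].** Suppose $dd^c\alpha=0$, $Q(\alpha,\alpha)>0$, $Q(\alpha,\omega_0)>0$ for some Gauduchon metric $\omega_0$, and $\int_D\alpha>0$ for all irreducible curves with $D^2<0$. Then $\alpha+dd^cu>0$ for some smooth $u$.

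The hypothesis needed for the diameter estimate is that $T<\infty$ and
$$\omega_0-T\,\mathrm{Ric}(\omega_0)=\chi+(db^c)^{1,1}\quad\text{for a Hermitian metric }\chi\text{ and a real 1-form }b.\tag{$*$}$$
On a Hopf surface $T<\infty$ for every initial metric [TW22, §§2, 4.4]. Since $b_2=0$, the form $\mathrm{Ric}(\omega_0)$ is exact, so $(*)$ holds with $\chi=\omega_0$.

**Lemma 1.** *Let $\omega_0\in\mathcal U$ and $\alpha=\omega_0-T\varrho$. Then $Q(\alpha,\alpha)=0$, $Q(\alpha,\varrho)>0$, $H^{0,2}(M)=0$, and $(*)$ holds. The set $\mathcal U$ is open among Gauduchon metrics, and $T$ is a smooth function on it.*

*Proof.* An irreducible curve $D$ with $D^2<0$ is either a $(-1)$-curve or, by adjunction, has $K_M\cdot D\ge0$. In both cases $\int_D\alpha>0$. Hence $Q(\alpha,\alpha)=0$.

We have $Q(\alpha,\omega_0)=\lim_{t\to T}Q(\omega(t),\omega_0)\ge0$. Suppose equality holds. Then we can solve $(\alpha+dd^cu)\wedge\omega_0=0$. The form $\alpha+dd^cu$ is anti-self-dual and its square has integral zero, so it vanishes. This contradicts $d\alpha=d\omega_0\neq0$. Thus $TQ(\alpha,\varrho)=Q(\alpha,\omega_0)>0$.

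A nonzero section of $K_M$ with divisor $D$ would give $Q(\alpha,\varrho)=-2\pi\int_D\alpha\le0$. So there is none, and $H^{0,2}(M)=0$ by Serre duality.

Since $d\alpha\ne0$, some real 1-form $\beta$ has $\int\alpha\wedge d\beta>0$. The form $(d\beta)^{1,1}$ is $dd^c$-closed and has integral zero on every curve. Buchdahl's criterion therefore applies to $\alpha+\epsilon(d\beta)^{1,1}$ for small $\epsilon>0$. This gives $(*)$.

Finally, $T$ is a simple zero of the polynomial $\int(\omega_0-t\varrho)^2$. For nearby initial metrics, the first positive zero $T'$ of this polynomial varies smoothly, and $(*)$ persists at time $T'$. All curves then have positive area on $[0,T']$, so $T'$ is the singular time. ∎

## 3. Proof of Theorem A

We use only $(*)$. Integrals of functions are taken against $\omega_0^2$, and constants are independent of $t$.

Write $\omega=\omega_0-t\,\mathrm{Ric}(\omega_0)+dd^c\varphi$ with $\sup\varphi=0$. By $(*)$,
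$$\omega=\chi_t+(d\gamma^c)^{1,1},\qquad\gamma=d\varphi+b_t,$$
where $b_t=(t/T)b$ and $\chi_t=(1-t/T)\omega_0+(t/T)\chi\ge c_0\omega_0$.

Since $dd^c\varphi\ge-C\omega_0$, the Hörmander–Tian integrability estimate gives $\int e^{-3p\varphi}\le C$ for all sufficiently small $p>0$. Fix such a $p$ with $p\sup|b|_0^2\le c_0$.

Let $f$ be Lipschitz with $|df|_\omega\le1$, let $\lambda\ge1$, and put $w=e^{\lambda f-p\varphi}$. Then $dw=w(\lambda\,df+pb_t-p\gamma)$. We claim that
$$\int w\tau\le C\lambda^2\int w.\tag{3.1}$$

Let $\omega'$ be either $\omega$ or $\omega_0$. In both cases $d\omega'=d\omega_0$, and Stokes' theorem gives
$$\int w(\chi_t-\omega)\wedge\omega'=\frac12\int w\,\langle\lambda\,df+pb_t-p\gamma,\gamma\rangle_{\omega'}\,\omega'^2-\int w\,\gamma^c\wedge d\omega_0.\tag{3.2}$$

First take $\omega'=\omega$. By completing the square and using (2.1),
$$\frac12\langle\lambda\,df+pb_t-p\gamma,\gamma\rangle_\omega\,\omega^2\le\frac{\lambda^2}{4p}\omega^2+\frac p4|b|_0^2\,\tau\,\omega_0^2 .$$
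Also $\chi_t\wedge\omega\ge\frac{c_0}2\tau\omega_0^2$. With (2.2) we obtain
$$\int w\tau\le C\lambda^2\int w+C\int w|\gamma|_0.\tag{3.3}$$

Next take $\omega'=\omega_0$. Young's inequality and $|df|_0^2\le\tau$ give
$$\int w|\gamma|_0^2\le C\lambda^2\int w\tau+C\int w .$$
By Cauchy–Schwarz, the last term of (3.3) is therefore at most $\frac12\int w\tau+C\lambda^2\int w$. This proves (3.1).

Since $e^{\lambda f}\le w$, (3.1) and Hölder's inequality give
$$\int|de^{\lambda f/2}|_0^2\le\frac{\lambda^2}4\int w\tau\le C\lambda^4\int w\le C\lambda^4\|e^{\lambda f}\|_{3/2}.$$
The Sobolev inequality of the fixed metric $\omega_0$, in real dimension four, yields
$$\|e^{\lambda f}\|_2\le C\lambda^4\|e^{\lambda f}\|_{3/2}.$$
Iterate this with $\lambda$ replaced by $(4/3)^j\lambda$. Since $\sum_{j\ge0}(3/4)^j=4$, we get $\|e^{\lambda f}\|_\infty\le C\lambda^{16}\|e^{\lambda f}\|_{3/2}$. By interpolation,
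$$\|e^{\lambda f}\|_\infty\le C\lambda^{24}\|e^{\lambda f}\|_1 .$$

Now take $f=-d_t(x,\cdot)$. Then
$$1\le C\lambda^{24}\Big(\int_{B_t(x,r)}\omega_0^2+e^{-\lambda r}\Big).$$
Choose $\lambda=Ar^{-25/24}$ with $A$ a large constant. Then $\lambda r\ge\lambda^{1/25}$, so $C\lambda^{24}e^{-\lambda r}\le\frac12$. The volume bound follows. It bounds the number of disjoint $r$-balls, which gives the diameter bound and precompactness. ∎

## 4. Proof of Theorem B

The Gauduchon metrics form an open subset of a Fréchet space, hence a Baire space. In this section function spaces are defined using $\omega_*$.

### 4.1 Limits of Lipschitz functions

Let $\omega_0\in\mathcal U$ and $\alpha=\omega_0-T\varrho$. For $\delta>0$, let $\mathcal F_\delta(\omega_0)$ be the set of Lipschitz functions $f$ of mean zero that satisfy $|df|_\omega\le1$ for some smooth metric of the form $\omega=\alpha+\delta\omega_*+dd^cu$.

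These sets increase with $\delta$. They are bounded in $W^{1,2}$, because $\int df\wedge d^cf\wedge\omega_*\le Q(\alpha+\delta\omega_*,\omega_*)$. If $t$ is close enough to $T$, then $\mathcal F_\delta$ contains every mean-zero function that is 1-Lipschitz for $\omega(t)$. Taking closures in $L^2$, define the nonempty compact set
$$\mathcal F(\omega_0)=\bigcap_{\delta>0}\overline{\mathcal F_\delta(\omega_0)} .$$

**Lemma 2.** *If $\mathcal F(\omega_0)=\{0\}$, then $\operatorname{diam}(M,\omega(t))\to0$.*

*Proof.* Suppose $d_{t_j}(x_j,y_j)\ge3r>0$ with $t_j\to T$. Let $f_j$ be $d_{t_j}(x_j,\cdot)$ minus its mean. Its values on $B_{t_j}(x_j,r)$ and on $B_{t_j}(y_j,r)$ differ by at least $r$. By Theorem A, $\|f_j\|_2$ is bounded below. A subsequence therefore converges to a nonzero element of $\mathcal F(\omega_0)$. ∎

**Lemma 3.** *Let $f\in\mathcal F(\omega_0)$ and $f'\in\mathcal F(\omega_0')$, and let $\alpha,\alpha'$ be the corresponding forms. Then*
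$$df\wedge d\omega_0=0.\tag{4.1}$$
*Moreover, for every smooth real form $\kappa$ of type $(2,0)+(0,2)$,*
$$\Big|\int df\wedge df'\wedge\kappa\Big|\le C\,Q(\alpha,\alpha')^{1/2}\|\kappa\|_2,\tag{4.2}$$
*where $C$ depends only on $\omega_*$.*

*Proof.* Choose $f_j\rightharpoonup f$ in $W^{1,2}$, with $f_j$ 1-Lipschitz for $\omega_j=\alpha+\delta_j\omega_*+dd^cu_j$ and $\delta_j\to0$. For a smooth function $\phi$,
$$\Big|\int\phi\,df_j\wedge d\omega_j\Big|=\Big|\int d\phi\wedge df_j\wedge\omega_j\Big|\le\Big(\int|d\phi|^2_{\omega_j}\omega_j^2\Big)^{1/2}\Big(\int\omega_j^2\Big)^{1/2}.$$
The first factor is at most $C_\phi\,Q(\omega_j,\omega_*)^{1/2}$. The second tends to zero, since $Q(\alpha,\alpha)=0$. As $d\omega_j\to d\omega_0$ smoothly, (4.1) follows.

Choose $f_k'$ and $\omega_k'$ in the same way. Then
$$\|\partial f_j\wedge\partial f'_k\|_2^2\le C\int df_j\wedge d^cf_j\wedge df'_k\wedge d^cf'_k\le C\,Q(\omega_j,\omega_k').$$
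Hence $|\int df_j\wedge df_k'\wedge\kappa|\le CQ(\omega_j,\omega'_k)^{1/2}\|\kappa\|_2$. Let $j\to\infty$ and then $k\to\infty$. ∎

### 4.2 Two generic conditions

Define the vector field $V$ by $\iota_V\omega_*^2=d\omega_0$. Equation (4.1) says that $Vf=0$.

**Lemma 4.** *The following conditions hold on a residual subset of $\mathcal U$.*

* **(G1)** *For each $f\in\mathcal F(\omega_0)$, $\operatorname{dist}_{L^2}(f,\mathcal F(\omega_0'))\to0$ as $\omega_0'\to\omega_0$.*
* **(G2)** *The fields $V$, $JV$, $[V,JV]$ are linearly independent almost everywhere.*

*Proof.* For (G1) we use Fort's classical semicontinuity argument. If $\omega_0'$ is close to $\omega_0$, then $\mathcal F_{\delta/2}(\omega_0')\subset\mathcal F_\delta(\omega_0)$. By compactness, the function $\omega_0\mapsto\operatorname{dist}(h,\mathcal F(\omega_0))$ is lower semicontinuous for each $h\in L^2$. It is therefore continuous at a residual set of points. Intersect these sets over a countable dense family of $h$.

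For (G2), near any given point take coordinates $z$ and a small closed ball $U$, centred at that point, on which $z\ne0$. Choose a global real 1-form $\psi$ such that the $(2,0)+(0,2)$ part $\kappa$ of $d\psi$ equals $\operatorname{Re}(|z|^2dz_1\wedge dz_2)$ near $U$. Then $\eta=\kappa-d\psi$ is a $dd^c$-closed $(1,1)$-form, and near $U$
$$d\eta=d|z|^2\wedge\operatorname{Re}(dz_1\wedge dz_2)\neq0 .$$
This form has zero wedge product with both $d|z|^2$ and $d^c|z|^2$. So for $\eta$, the fields $V,JV$ span the complex tangent lines of the spheres $|z|=\text{const}$. In particular $V\wedge JV\wedge[V,JV]\neq0$ on $U$.

For $\omega_0+a\eta$, at each point of $U$, the 3-vector $V\wedge JV\wedge[V,JV]$ is a polynomial in $a$ with nonzero leading coefficient. By Fubini's theorem, its zero set in $U$ is null for almost every $a$. The measure of this zero set is upper semicontinuous in the metric. So the measure vanishes on a dense $G_\delta$. Now cover $M$ by finitely many such balls. ∎

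The existence of $\eta$ also shows that Kähler metrics are nowhere dense among Gauduchon metrics. Theorem B therefore follows from Lemmas 1, 2 and 4 and the next proposition.

### 4.3 Perturbing the torsion

**Proposition 5.** *If $\omega_0\in\mathcal U$ satisfies (G1) and (G2), then $\mathcal F(\omega_0)=\{0\}$.*

*Proof.* Let $f\in\mathcal F(\omega_0)$. It suffices to show that $df=0$ near each point where the three fields in (G2) are independent.

Near such a point take a small flow box $I\times D\subset\mathbb R_x\times\mathbb R^3_y$ with $V=\partial_x$. The form $d\omega_0$ is closed and $\iota_Vd\omega_0=0$. So it is the pullback of a volume form $\mu$ on $D$. By (4.1), $f=f(y)$. For a form $\kappa$ compactly supported in the box, write $\pi_*\kappa=\int_I\iota_V\kappa\,dx$.

*Step 1: lifting 1-forms.* Fix an interval $I'\Subset I$. We claim that every smooth compactly supported 1-form $b$ on $D$ equals $\pi_*\kappa$ for some real $\kappa$ of type $(2,0)+(0,2)$, supported in $I'\times D$, with $\|\kappa\|_2\le C\|b\|_2$.

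At each point, $\kappa\mapsto\iota_V\kappa$ is an isomorphism from the real forms of this type onto the annihilator of $V$ and $JV$. This annihilator is a plane in $T_y^*D$. Let $\Pi_{x,y}$ be the orthogonal projection onto it. Since $[V,JV]\notin\operatorname{span}(V,JV)$, the plane is not constant on any interval of $x$. So for a nonzero cutoff $\zeta\ge0$ supported in $I'$, the matrix $S_y=\int\zeta(x)\Pi_{x,y}\,dx$ is positive definite, uniformly on our small box. Defining $\kappa$ by $\iota_V\kappa=\zeta\,\Pi S^{-1}b$ proves the claim.

Fix three disjoint intervals $I_-<I_0<I_+$. Given $b$, let $\kappa_-,\kappa_0,\kappa_+$ be its lifts supported over these intervals.

*Step 2: the perturbation.* Since $H^{0,2}(M)=0$, Hodge theory gives a real 1-form $\psi$ with $\|\psi\|_2\le C\|\kappa_0\|_2$ such that $\eta=\kappa_0-d\psi$ has type $(1,1)$. Then $dd^c\eta=0$ and $d\eta=d\kappa_0$. By Stokes' theorem,
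$$Q(\eta,\varrho)=0,\qquad Q(\eta,\eta)=-\int\kappa_0^2,\qquad|Q(\eta,\alpha)|\le C\|\kappa_0\|_2 .$$

For small $a$ let $\omega_a=\omega_0+a\eta$, with singular time $T_a$, and put $\alpha_a=\omega_a-T_a\varrho$. Differentiating $Q(\alpha_a,\alpha_a)=0$ gives $\partial_aT_a|_{a=0}=Q(\eta,\alpha)/Q(\varrho,\alpha)$. Also $2Q(\alpha,\alpha_a)=-Q(\alpha_a-\alpha,\alpha_a-\alpha)$. Therefore
$$\limsup_{a\to0}a^{-2}Q(\alpha,\alpha_a)\le C\|b\|_2^2,\tag{4.3}$$
with $C$ independent of $b$.

*Step 3: comparing the two ends of the box.* By (G1) there are $f_a\in\mathcal F(\omega_a)$ converging to $f$ in $L^2$, and hence weakly in $W^{1,2}$. In the box, (4.1) reads
$$df_a\wedge\mu=-a\,df_a\wedge d\kappa_0 .$$
So over $I_\pm$ the function $f_a$ equals a function $f_a^\pm(y)$. Put $v_a=(f_a^+-f_a^-)/a$. Integration in $x$ gives $v_a\mu=-\pi_*(df_a\wedge d\kappa_0)$. Hence $v_a\rightharpoonup v$ in $L^2(D)$, where
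$$v\mu=-\pi_*(df\wedge d\kappa_0)=-df\wedge db .$$
It follows that
$$\frac1a\int df\wedge df_a\wedge(\kappa_+-\kappa_-)=\int_Ddf\wedge dv_a\wedge b=-\int_Dv_a\,df\wedge db\longrightarrow\int_Dv^2\mu .$$
Comparing with (4.2) and (4.3), we obtain
$$\|df\wedge db\|_{L^2(D)}\le C\|b\|_{L^2(D)}\qquad\text{for every }b.$$

Take $b=\zeta(y)\sin(Ny_i)\,dy_j$ with $\zeta\in C_c^\infty(D)$, divide by $N$, and let $N\to\infty$. We get $\zeta\,df\wedge dy_i\wedge dy_j=0$ for all $i,j,\zeta$. Thus $df=0$ in the box. ∎

## 5. The standard class: a criterion for collapse

### 5.1 An invariant frame

On $M=H_\ell$ put
$$\rho=\log|z|^2\in\mathbb R/\ell\mathbb Z,\qquad\Theta=d\rho\wedge d^c\rho,\qquad\sigma=dd^c\rho\ge0 .$$
Then $\omega_H=\Theta+\sigma$, $\Theta^2=\sigma^2=0$, and $\mathrm{Ric}(\omega_H)=2\sigma$.

The flow from $\omega_H+dd^c\varphi_0$ has $T=\frac12$. With $s=\frac12-t$, it is given by
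$$\omega=\Theta+2s\sigma+dd^c\varphi,\qquad\dot\varphi=\log(\omega^2/\omega_H^2)+\text{const},\tag{5.1}$$
where we are free to choose the constant. By [TW15, §8] or [E, Theorem 1.1], $\omega\le C\omega_H$. Elliptic estimates then bound the gradient and the Riemannian Laplacian of $\varphi$ with respect to $\omega_H$.

The vector fields
$$W=z_1\partial_1+z_2\partial_2,\qquad Z=\bar z_2\partial_1-\bar z_1\partial_2$$
form a divergence-free unitary frame for $\omega_H$. The frame is invariant on the compact group $M=(\mathbb R/\ell\mathbb Z)\times SU(2)$. Write $W=\partial_\rho-\frac i2\xi$, where $\xi$ generates $z\mapsto e^{i\theta}z$. Then
$$Z\rho=0,\qquad[W,Z]=-Z,\qquad[\bar W,Z]=Z,\qquad[Z,\bar Z]=-i\xi .$$
In this frame the metric (5.1) has components
$$g_{W\bar W}=1+W\bar W\varphi,\qquad g_{Z\bar W}=Z\bar W\varphi,\qquad g_{Z\bar Z}=2s+L\varphi .$$
Here $L=\partial_\rho+\Delta_b$, and $\Delta_b=\frac12(Z\bar Z+\bar ZZ)$ is the sub-Laplacian of $S^3$. We integrate functions against Haar probability measure, so $\int g_{Z\bar Z}=2s$.

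**Remark.** The frame also gives an explicit example of the behaviour in Theorem B, outside the class of $\omega_H$. Let $\theta_1,\theta_2$ be the dual coframe, and let $\vartheta=\theta_1+\epsilon\theta_2$ with $\epsilon\neq0$ real. Then $i\vartheta\wedge\bar\vartheta+(1-2t)\sigma$ is an invariant, hence Gauduchon, solution of the flow. The real and imaginary parts of $Z-\epsilon W$ generate the whole Lie algebra. By Chow's theorem the diameter is $O(\sqrt{1-2t})$.

**Lemma 6.** *The functions $u=(\varphi-\int\varphi)/2s$ are precompact in $L^1$, and $\operatorname{osc}\varphi\le Cs^{1/5}$.*

*Proof.* The function $1+Lu=g_{Z\bar Z}/2s$ is a probability density. The mean of $u$ over the spheres $\rho=\text{const}$ is recovered from that of $Lu$ by integrating in $\rho$. The remaining part $u^\perp$ satisfies
$$u^\perp(\rho)=-\int_0^\infty e^{r\Delta_b}(Lu)^\perp(\rho+r)\,dr .$$
The heat kernel of $\Delta_b$ is a smooth probability density, and it converges exponentially to $1$. So $u$ is the convolution of $Lu$ with a fixed $L^1$ function on the group $M$. Such a convolution is a compact operator on $L^1$, since the kernel can be approximated in $L^1$ by smooth kernels.

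The oscillation bound follows from $\|\varphi-\int\varphi\|_1\le Cs$ and the gradient bound. ∎

### 5.2 The criterion

**Proposition 7.** *Suppose that $\omega^2/\omega_H^2=o(s^2)$ locally uniformly on $M\setminus\{p\}$ for some point $p$. Then $\operatorname{diam}(M,\omega(t))\to0$.*

*Proof.* We may assume $p=(1,0)$. Take any sequence $t\to T$ and any functions $f=d_t(x_t,\cdot)$. These are uniformly Lipschitz for $\omega_H$. After passing to a subsequence, $f\to f_\infty$ uniformly, $df\to df_\infty$ weak-$*$ in $L^\infty$, and $u\to u_\infty$ in $L^1$. We must show that $f_\infty$ is constant.

Since $|Zf|^2\le g_{Z\bar Z}$,
$$\|Zf\|_2^2\le2s.\tag{5.2}$$
Thus $f_\infty$ is annihilated by $Z$, $\bar Z$ and their bracket. So $f_\infty=f_\infty(\rho)$.

The Riemannian Laplacian $\Delta_H\varphi$ is bounded and tends to zero weak-$*$, while $u$ converges in $L^1$. Therefore
$$\|\nabla\varphi\|_2^2=-2s\int u\,\Delta_H\varphi=o(s).\tag{5.3}$$

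Next, expand
$$\omega^2/\omega_H^2=g_{Z\bar Z}+2s\,W\bar W\varphi+(dd^c\varphi)^2/\omega_H^2 .$$
For smooth $\phi$ we have $\int\phi\,(dd^c\varphi)^2=-\int d\varphi\wedge d^c\varphi\wedge dd^c\phi$. By (5.3), the last two terms of the expansion are $o(s)$ as distributions. So the probability measure $1+Lu_\infty$ is supported at $p$, that is,
$$1+Lu_\infty=\delta_p.\tag{5.4}$$

Let $E=g_{W\bar W}Zf-g_{Z\bar W}Wf$. This is the derivative of $f$ along a vector of squared length $g_{W\bar W}\det g$. Hence $E=o(s)$ locally uniformly away from $p$. Using $ZW=(W+1)Z$ gives the identity of distributions
$$Z\big(f-Wf\,\bar W\varphi\big)=E-(W+1)\big(Zf\,\bar W\varphi\big).\tag{5.5}$$

We test (5.5) using a real function in the range of $Z$. The function $S=z_1(|z_1|^2-2|z_2|^2)/|z|^3$ satisfies
$$Z\bar ZS=-3S,\qquad Z\bar Z\bar S=-4\bar S,\qquad\xi S=iS,\qquad S(p)=1 .$$
Let $\zeta(\rho)$ be real, smooth and supported away from $\rho=0$. Put $Y=\zeta\operatorname{Im}S$. Then $Y=ZY'$ for a smooth $Y'$ that vanishes near $p$. Testing (5.5) against $Y'$, and using (5.2) and (5.3), gives
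$$\int\big(f-Wf\,\bar W\varphi\big)Y=o(s).$$
The imaginary part says that $\int(\partial_\rho f\,\xi\varphi-\xi f\,\partial_\rho\varphi)Y=o(s)$. Integrate by parts and divide by $2s$ to get
$$\int u\,(\partial_\rho f\,\xi Y-\xi f\,\partial_\rho Y)\to0 .$$
In the limit,
$$\int\zeta f_\infty'\,U\,d\rho=0,\qquad U(\rho)=\int_{S^3}u_\infty(\rho,\cdot)\operatorname{Re}S .$$

By (5.4) and $\Delta_bS=-\frac72S$, the distribution $U'-\frac72U$ is a nonzero multiple of the Dirac mass at $\rho=0$. So on $(0,\ell)$ the function $U$ is a nonzero multiple of $e^{7\rho/2}$. Since $\zeta$ was arbitrary, $f'_\infty=0$ almost everywhere. ∎

## 6. Proof of Theorem C

We construct solutions whose potential keeps a nondegenerate minimum up to the singular time.

### 6.1 A barrier

**Lemma 8.** *There is an absolute constant $C_0$ with the following property. Let $0<h\le\frac1{20}$, $0<s\le\nu$ and $\delta>0$ satisfy*
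$$C_0\delta^2\nu\le h^8,\qquad C_0(1+\nu/h)\le\ell,\qquad C_0(\nu h+\nu^2/h^2)\le s\ell.\tag{6.1}$$
*Let $\frac12\le|p|\le2$ and $y=(z-p)/\delta$. Let $q$ be a real quadratic form with $\frac12|y|^2\le q\le2|y|^2$. Then there is a continuous function $\Psi$ on $M$ with $\frac12\Theta+s\sigma+dd^c\Psi\ge0$ such that:*

* *$\Psi=q$ on $\{|y|^2\le\nu\}$, and $\Psi\ge\nu/2$ elsewhere;*
* *$\Psi\le q$ on $\{C_0\delta|y|\le h\}$;*
* *$\Psi\le C_0\nu\big(|\log(\delta^2\nu)|+\nu/h^2\big)$ on $M$.*

*Proof.* After a unitary map and a dilation, which change $\delta$ by a bounded factor, we may assume $p=(p_1,0)$ with $p_1=\sqrt{1-h}$. Consider the pluricomplex Green function of the unit ball,
$$G_0=\log\frac{|z_1-p_1|^2+h|z_2|^2}{|1-p_1z_1|^2}=\log\Big(1-\frac{h(1-|z|^2)}{|1-p_1z_1|^2}\Big).$$
On $|z|=1$ we have $G_0=0$ and $\partial_\rho G_0\le4/h$. On $|z|=\frac12$ we have $G_0+h\rho>-6h$.

Put $\Lambda=1000\nu/h$ and $B=2500\nu/h^2$. On $\mathbb C^2\setminus\{0\}$ define
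$$G=\begin{cases}\max(G_0+h\rho,\,-6h),&|z|\le\frac12,\\ G_0+h\rho,&\frac12\le|z|\le1,\\ \frac5h\big(\rho-\frac{\rho^2}{2\Lambda}\big),&0\le\rho\le\Lambda,\\ B,&\rho\ge\Lambda.\end{cases}$$
The radial derivative jumps upward across $|z|=1$. Hence $dd^cG\ge-\Theta/(200\nu)$. Also $G=-6h$ for $\rho\le-6$.

Therefore $\Gamma=G-(B+6h)\rho/\ell$, restricted to $-7\le\rho\le\ell-7$, defines a function on $M$. By (6.1),
$$100\nu\,dd^c\Gamma\ge-\tfrac12\Theta-s\sigma .$$
The formulas for $G$ give
$$\log\big(h\min(|z-p|^2,1)\big)-C\le\Gamma\le B+C\quad\text{everywhere},$$
$$\Gamma\le\log(|z-p|^2/h^2)+C\quad\text{for }|z-p|\le h/4 .$$

Put $m=|y|^2/\nu$ and define
$$\Psi_1=\begin{cases}q,&q\le2\nu,\\2\sqrt{2\nu q}-2\nu,&q\ge2\nu,\end{cases}\qquad\Psi_2=50\nu\log\frac m{50},\qquad\Psi_3=100\nu\Big(\Gamma+\log\frac{h^2}{C_1\delta^2\nu}\Big).$$
Choose the absolute constant $C_1$ so that $\Psi_3\le100\nu\log(m/100)$ for $|z-p|\le h/4$. On this ball all three functions are at most $q$, because $\log x\le x/e$. The function $\Psi_1$ is convex and $\Psi_2$ is plurisubharmonic.

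At $m=50e$ we have $\Psi_1\le4\nu\sqrt m<50\nu=\Psi_2$. Let $m_*=C_2h^{-6}$ with $C_2$ a large absolute constant. By (6.1), $\{m\le m_*\}\subset\{|z-p|\le h/4\}$. By the lower bound for $\Gamma$, we have $\Psi_3>\Psi_2$ at $m=m_*$, and $\Psi_3\ge\nu$ outside $\{m\le m_*\}$. The function
$$\Psi=\begin{cases}\max(\Psi_1,\Psi_2,\Psi_3),&m\le50e,\\ \max(\Psi_2,\Psi_3),&50e\le m\le m_*,\\ \Psi_3&\text{elsewhere}\end{cases}$$
therefore has all the stated properties. ∎

### 6.2 Scales

For a large constant $K_0$ put
$$K_k=2^kK_0,\qquad s_0=\tfrac12,\qquad s_{k+1}=K_k^{-6}s_k,\qquad t_k=\tfrac12-s_k,$$
$$\nu_k=K_k^2s_k,\qquad r_k^2=K_k^5s_k,\qquad h_k=s_k^{1/10}/20,\qquad\delta=e^{-\sqrt{K_0}} .$$
Then $s_k=\frac12K_0^{-6k}2^{-3k(k-1)}$. So for any fixed $A,\gamma>0$,
$$\sup_kK_k^As_k^\gamma\le C_{A,\gamma}K_0^A,\qquad\text{and hence}\qquad\sup_k\delta K_k^As_k^\gamma\to0\ \text{ as }K_0\to\infty.\tag{6.2}$$
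For large $K_0$ we also have, for all $k$,
$$|\log(\delta^4s_{k+1}/2)|\le K_k,\qquad|\log(\delta^2\nu_k)|\le K_k.\tag{6.3}$$

We choose $K_0$ large first, and then $\ell$ large. By (6.2), condition (6.1) holds for $(h,s,\nu)=(h_k,s_{k+1},\nu_k)$ for every $k$, and also for $(\frac1{20},\frac12,4r_0^2)$. Moreover $C_0\delta r_k\le h_k$.

Use coordinates $x$ defined by $z=(1,0)+\delta x$, and normalize (5.1) by $\dot\varphi=\log(\delta^4\omega^2/\omega_H^2)$. In these coordinates the equation is
$$\dot\varphi=F(D^2\varphi,x,t):=\log\det(a_{i\bar j}+\varphi_{i\bar j})+\log|z|^4 .$$
The coefficients $a_{i\bar j}$ are those of $\Theta+2s\sigma$. They and their derivatives are $O(\delta^2)$.

Consider the following statement.

> **$(\mathrm H_k)$** There are a number $m_k$, a point $x_k$ with $|x_k|\le1$, and a quadratic form $q_k$ with $\frac34|y|^2\le q_k\le\frac54|y|^2$, such that, with $y=x-x_k$,
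> $$|\varphi(t_k)-m_k-q_k(y)|\le|y|^2/K_k\quad\text{for }|y|\le r_k,$$
> and $\varphi(t_k)\ge m_k+r_k^2/4$ on the rest of $M$.

To start, apply Lemma 8 with $q=|x|^2$ and $(h,s,\nu)=(\frac1{20},\frac12,4r_0^2)$. The resulting function satisfies $\omega_H+dd^c\Psi\ge\frac12\omega_H$. Apply Richberg's smoothing theorem, leaving $\Psi$ unchanged on $\{|x|\le\frac32r_0\}$. We obtain a smooth $\varphi_0$ with $\omega_H+dd^c\varphi_0>0$ that equals $|x|^2$ on this ball and exceeds $r_0^2/2$ outside $\{|x|\le r_0\}$.

Every smooth function sufficiently $C^2$-close to $\varphi_0$ satisfies $(\mathrm H_0)$, with $q_0=|y|^2$ and $x_0$ its minimum point. This is the open set in Theorem C.

### 6.3 The induction

In this subsection, $C$ denotes absolute constants.

**Lemma 9.** *If $K_0$ is large, then $(\mathrm H_k)$ holds for all $k$, and*
$$|x_{k+1}-x_k|+\|q_{k+1}-q_k\|\le C/K_k,\qquad|m_{k+1}-m_k|\le Cs_k.\tag{6.4}$$

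*Proof.* Assume $(\mathrm H_k)$. Write $K=K_k$, $\theta=1/K$ and $\nu=\nu_k$, so that $\theta\nu=Ks_k$. Throughout, $t\in[t_k,t_{k+1}]$.

*Global lower bound.* Apply Lemma 8 at the point $x_k$, with $q=q_k-\theta|y|^2$ and parameters $(h_k,s_{k+1},\nu)$. By (6.3), $\Psi\le CK^4s_k\le r_k^2/4$. Hence $\varphi(t_k)\ge m_k+\Psi$ on $M$.

At a spatial minimum of $\varphi(t)-\Psi$, the function $\varphi$ touches $\Psi$ from above up to a constant. So $\frac12\Theta+s_{k+1}\sigma+dd^c\varphi\ge0$ at that point. It follows that $\omega\ge\frac12\Theta+s_{k+1}\sigma$ there, and $\dot\varphi\ge\log(\delta^4s_{k+1}/2)\ge-K$. Thus
$$\varphi(t)\ge m_k+\Psi-\theta\nu\quad\text{on }M.\tag{6.5}$$

*Local bounds.* Let $c_k=F(D^2q_k,x_k,t_k)$, so that $|c_k|\le C$, and put
$$P=m_k+q_k(y)+c_k(t-t_k).$$
By (6.2), $|F(D^2q_k,x,t)-c_k|\le\theta$ on the ball $|y|^2\le\nu$. With $b=(1-|y|^2/\nu)^{-1}$, we claim that on this ball
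$$-3\theta|y|^2-C\theta(t-t_k)\le\varphi-P\le\theta|y|^2+C\theta(t-t_k)+\big(\theta\nu+3(t-t_k)\big)\log b.\tag{6.6}$$
Both inequalities hold at $t=t_k$.

For large $C$, the sum of $P$ and the left side is a subsolution. By (6.5), it lies below $\varphi$ on $|y|^2=\nu$.

The right side tends to $+\infty$ at $|y|^2=\nu$. The complex Hessian of $\log b$ has eigenvalues $b/\nu$ and $b^2/\nu$, and the coefficient of $\log b$ is at most $2\theta\nu$. So $F$, evaluated on the sum of $P$ and the right side, is at most
$$c_k+\theta+\log\big((1+C'\theta b)(1+C'\theta b^2)\big)\le c_k+(1+2C')\theta+3\log b ,$$
with $C'$ absolute. For large $C$ this sum is therefore a supersolution. The comparison principle proves (6.6). In particular,
$$|\varphi-P|\le C\theta s_k\quad\text{for }|y|^2\le s_k .$$

*Regularity.* Put $v(y',t')=s_k^{-1}(\varphi-P)(\sqrt{s_k}\,y',\,t_k+s_kt')$. Then $|v|\le C\theta$ on $B_1\times[0,1-K^{-6}]$. It solves an equation $\partial_{t'}v=\widetilde F(D^2v,y',t')$, where $\widetilde F$ is uniformly smooth and uniformly elliptic near the zero matrix. By (6.2), $\widetilde F(0,\cdot,\cdot)$ is $O(\theta)$ in $C^4$.

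Cut off this inhomogeneous term in a slightly larger cylinder and apply the implicit function theorem. This gives an exact solution $v_0$ on our cylinder with $\|v_0\|_{C^{4,1/2}}\le C\theta$.

We now use Wang's parabolic version [W, Corollary 1.2] of Savin's small perturbation theorem. It applies to an elliptic operator that is smooth and uniformly elliptic in a neighbourhood of the Hessians of a smooth solution $v_0$. It states that any solution sufficiently close to $v_0$ in $L^\infty$ has its Hessian in that neighbourhood, and satisfies a uniform $C^{2,1/2}$ bound, on the cylinder of half the size.

Schauder estimates then bound the higher derivatives of $v$. Applied to the linear equation satisfied by $v-v_0$, they give $\|v\|_{C^3(B_{1/4})}\le C\theta$ at the final time. That is,
$$|D^j(\varphi-P)(t_{k+1})|\le C\theta s_k^{1-j/2}\qquad\big(j\le3,\ |y|\le\sqrt{s_k}/4\big).\tag{6.7}$$

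*The next scale.* By (6.7), $\varphi(t_{k+1})$ is uniformly convex on this ball. It has a minimum $m_{k+1}$ at a point $x_{k+1}$ with $|x_{k+1}-x_k|\le C\theta\sqrt{s_k}$. Let $q_{k+1}$ be the quadratic part of its Taylor expansion there. Then (6.4) holds. Since $\sum C/K_k=2C/K_0$ is small, $x_{k+1}$ and $q_{k+1}$ stay in the required ranges.

We have $r_{k+1}^2=32s_k/K$. So for $|x-x_{k+1}|\le r_{k+1}$ the Taylor remainder is at most
$$C\theta K^{-1/2}|x-x_{k+1}|^2\le|x-x_{k+1}|^2/K_{k+1}.$$
Elsewhere, $\varphi(t_{k+1})-m_{k+1}$ is at least:

* $r_{k+1}^2/2$ on the rest of $\{|y|\le\sqrt{s_k}/4\}$, by convexity;
* $s_k/32-C\theta s_k$ on $\{\sqrt{s_k}/4\le|y|\le\sqrt\nu\}$, by (6.6);
* $\nu/2-\theta\nu-Cs_k$ on the rest of $M$, by (6.5).

Each of these exceeds $r_{k+1}^2/4$ when $K_0$ is large. This proves $(\mathrm H_{k+1})$. ∎

### 6.4 Conclusion

Constants may now depend on the solution. By (6.4), the points $x_k$ converge to a point $p\in M$, and $r_k\to0$. Fix a compact subset of $M\setminus\{p\}$. Let $t\in[t_j,t_{j+1}]$ with $j$ large, and put $k=\lfloor j/5\rfloor$.

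On the compact set, $(\mathrm H_k)$ gives $\varphi(t_k)\ge m_k+K_k^5s_k/4$. Since $s_j^{1/5}\le Cs_k$, Lemma 6 and (6.4) give $\varphi(t_j)\le m_k+Cs_k$. By (2.2), $\ddot\varphi=-R\le C$. Therefore
$$\dot\varphi(t)\le\frac{\varphi(t_j)-\varphi(t_k)}{t_j-t_k}+C\le-\frac{K_k^5}4+C\le-2^j+C .$$
On the other hand, $\log\frac1{T-t}\le Cj^2$. This proves part 1 of Theorem C.

If $R(x,t)\le N/(T-t)$ at some point $x$, then integrating $\partial_t\log\omega^2=-R$ gives $\omega^2\ge c(T-t)^N\omega_H^2$ at $x$. So part 1 implies part 2. Part 3 follows from part 1 and Proposition 7. ∎

## 7. When the circle does appear

Let $M$ be a primary Hopf surface of class 1. In the notation of [E], let $\hat\omega=dd^c\Phi/\Phi$ be the Gauduchon–Ornea metric. Put $\rho=\log\Phi$, a circle-valued function on $M$, and define $\Theta$ and $\sigma$ as before. The holomorphic vector field $W=2k_1z_1\partial_1+2k_2z_2\partial_2$ satisfies $W\rho=1$.

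**Proposition 10.** *Let $\omega_0=\hat\omega+dd^c\varphi_0$ with $(\operatorname{Im}W)\varphi_0=0$. Then every subsequential Gromov–Hausdorff limit of the flow as $t\to T=\frac12$ is a circle of positive length.*

*Proof.* By [E], $dd^c\Theta=0$ and $\omega=\Theta+(1-2t)\sigma+dd^c\varphi\le C\hat\omega$, with $\varphi$ bounded. Along a subsequence, the distance functions converge uniformly, and $\varphi\to\varphi_\infty$ in $C^1$ and weakly in $W^{2,2}$.

We have $\int\omega\wedge\Theta\to0$. The kernel of $\Theta$ is the contact distribution of the strictly pseudoconvex level sets of $\rho$. As in (5.2), the limiting distance therefore depends only on the values of $\rho$.

We also get $\Theta\wedge dd^c\varphi_\infty=0$. Multiplying by $\varphi_\infty$ and integrating by parts shows that $\varphi_\infty$ is a function of $\rho$. The equation then says that it is constant.

The symmetry is preserved by the flow, so $\mu=\rho+W\varphi$ is a real circle-valued function. It satisfies $\mu_{\bar j}=W^ig_{i\bar j}$. Hence $|d\mu|_\omega^2=g_{W\bar W}\le C$. Since $\mu\to\rho$ uniformly, the limiting distance dominates a positive multiple of the standard distance on the circle. The limit is thus a length space homeomorphic to a circle, and so is isometric to a round one. ∎
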